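\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\hL}{\widehat{L}}
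\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\CO}{CO}
\DeclareMathOperator{\OC}{OC}
\DeclareMathOperator{\Cl}{Cl}

\title{Potential functions on products of flag manifolds\\
and eigenvalue problems on graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A flow on a finite graph with values in the centralizer of an integral
companion matrix over the Novikov field assigns a list of invariant factors
to each edge. We use Lagrangian Floer theory to prove that the valuations
of these invariant factors are the eigenvalues of a flow of Hermitian
matrices. This gives solutions of the tetrahedral Horn problem in every
rank, and flows in $\bR^3$ with prescribed lengths. It also shows that
fibers of the integrable systems on the Grassmannian of planes attached
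to any two triangulations intersect, if they correspond to the same member
of an explicit family of relative critical points on the mirror.
\end{abstract}

\section{Introduction}

The eigenvalues of a sum of two Hermitian matrices and the invariant
factors of a product of two matrices over a valuation ring obey the same
inequalities \cite{Ful}. This central fact about Horn's problem concerns
a single relation $A+B=C$. Much less is known when several relations are
imposed at once. The first case is the \emph{tetrahedral Horn problem}
\cite{CSW,ACF}, which asks for the possible spectra of
\[
 A,\quad B,\quad C,\quad A+B,\quad B+C,\quad A+B+C .
\]
The set of solutions is neither convex nor polyhedral. Its description by
Alekseev, Christandl and Fraser \cite{ACF} consists of infinitely many
inequalities involving norms of $6j$-symbols.

The difficulty has a geometric origin. One relation is the vanishing of a
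moment map, whereas several relations ask for an intersection of level
sets of moment maps which do not commute. A basic example lives on the
Grassmannian $\Gr(2,m)$, whose points give $m$-gons in $\bR^3$ \cite{HK}.
The lengths $u(i,j)$ of the sides and of the diagonals in a triangulation
$\Gamma$ form a completely integrable system. We write its fibers as
$L_\Gamma(u)$. The potential function of the torus fibers is
\begin{equation} \label{eq:W}
 W_\Gamma=\sum \left(
 \frac{y(i,j)y(j,k)}{y(i,k)}+\frac{y(i,j)y(i,k)}{y(j,k)}
 +\frac{y(i,k)y(j,k)}{y(i,j)}\right),
\end{equation}
where $i<j<k$ runs over the triangles of $\Gamma$ and $y(i,j)$ has
valuation $u(i,j)$. Nohara and Ueda \cite{NU} proved that these functions
glue by cluster transformations, which are the Pl\"ucker relations for
$1/y(i,j)$. One may ask when two fibers identified by this gluing actually
meet. This is an eigenvalue problem for $2\times2$ matrices on the planar
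graph $\Gamma\cup\Gamma'$. We prove an existence theorem of this kind for
all graphs and for matrices of any size.

Let $\Lambda$ be the Novikov field over $\bC$, with parameter $T$,
valuation $\val$ and valuation ring $\Lambda_0$. It is algebraically closed
and contains $\bC((T))$. For $g\in GL_n(\Lambda)$, let
\[
 \lambda(g)=(\lambda_1(g)\ge\dots\ge\lambda_n(g))
\]
be the valuations of its invariant factors. Thus the sum of the last $k$
entries is the least valuation of a $k\times k$ minor. For a monic
polynomial $P\in\Lambda_0[t]$ of degree $n$, set
\[
 J_P=\bigl(\Lambda[t]/(P)\bigr)^\times .
\]
The basis $1,t,\dots,t^{n-1}$ identifies $J_P$ with the centralizer in
$GL_n(\Lambda)$ of the companion matrix of $P$.

A \emph{flow} on a finite oriented graph assigns an element of an abelian
group to each edge, so that the incoming and outgoing totals agree at each
vertex. Loops and multiple edges are allowed. Our main theorem converts
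multiplicative flows into additive ones.

\begin{theorem} \label{th:main}
Let $(g_\epsilon)$ be a flow on a finite graph with values in $J_P$.
Then there is a flow $(\xi_\epsilon)$ of $n\times n$ Hermitian matrices on
the same graph such that $\xi_\epsilon$ has spectrum $\lambda(g_\epsilon)$
for every edge $\epsilon$.
\end{theorem}

For two vertices joined by three edges, this follows from the relation
between eigenvalues and invariant factors recalled above. By planar
duality, Theorem \ref{th:main} also has a form in terms of vertices.

\begin{corollary} \label{cr:planar}
Assign an element $g_v\in J_P$ to each vertex of a finite planar graph.
Then there are Hermitian matrices $\xi_v$ such that $\xi_v-\xi_{v'}$ has
spectrum $\lambda(g_v/g_{v'})$ whenever $v$ and $v'$ are adjacent.
In particular, for any $g_1,g_2,g_3\in J_P$, the six lists
\[
 \lambda(g_1),\ \lambda(g_2),\ \lambda(g_3),\
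 \lambda(g_1g_2),\ \lambda(g_2g_3),\ \lambda(g_1g_2g_3)
\]
solve the tetrahedral Horn problem.
\end{corollary}

We return to the Grassmannian. Take $\kappa\in\Lambda_0\setminus\{0\}$ and
$s_1,\dots,s_m\in\Lambda^\times$, and consider the Pl\"ucker coordinates
\begin{equation} \label{eq:p}
 p_{ij}=\frac1\kappa\left(\frac{s_j}{s_i}-\frac{s_i}{s_j}\right),
 \qquad 1\le i<j\le m .
\end{equation}

\begin{theorem} \label{th:main2}
Assume that $u(i,j)=-\val p_{ij}$ is positive for all $i<j$.
\begin{enumerate}
\item For every triangulation $\Gamma$, the point $y(i,j)=1/p_{ij}$ is a
critical point of $W_\Gamma$ with respect to the variables attached to the
diagonals.
\item For any two triangulations $\Gamma$ and $\Gamma'$, the fibers
$L_\Gamma(u)$ and $L_{\Gamma'}(u)$ intersect. Here the symplectic form is
scaled to match the perimeter prescribed by $u$.
\end{enumerate}
\end{theorem}

On general graphs, the case $n=2$ gives the following elementary statement.

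\begin{corollary} \label{cr:R3}
A finite graph has a flow $(\xi_\epsilon)$ in $\bR^3$ with
$|\xi_\epsilon|=r_\epsilon$ in each of the following cases.
\begin{enumerate}
\item The graph has no bridge, and $r_\epsilon=|\varphi_\epsilon|+c$ for a
real flow $\varphi$ and a constant $c>0$.
\item All $r_\epsilon$ are non-negative, and each edge $\epsilon$ with
$r_\epsilon>0$ lies on a cycle along which $r\ge r_\epsilon$.
\end{enumerate}
\end{corollary}

The special case of constant length is the statement conjectured by Jain
\cite{Jain}; see \cite{HMM} for recent work on it.

To prove Theorem \ref{th:main}, we first reduce to relations $B=A+Y$ in
which $Y$ has rank one. Such a relation defines a Lagrangian $PU(n)$ in a
product of two flag manifolds and a projective space. Its Floer
differential vanishes when the terms of its potential function are the
coefficients of a Darboux transformation of the Toda lattice, and a flow
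in $J_P$ supplies such coefficients at all vertices simultaneously. The
roots of $P$ play the role of equivariant parameters. We realize them as
weights of holomorphic disks in a finite-dimensional Borel construction.
The Cardy relation then forces an intersection point.

\begin{remark}
Several ideas in the proof have earlier sources. The relation between flag
manifolds, Toda lattices and regular centralizers comes from
\cite{Kos,GK,Kim,Rie}, and the principle that regular centralizers are
mirror to Hamiltonian group actions is due to Teleman \cite{Tel}. Floer
theory of homogeneous Lagrangians was initiated by Evans and Lekili
\cite{EL}. The closest computation is that of Smith \cite{Smi}, who
evaluated the closed--open map on invariant subvarieties and used
$B$-fields to prove non-displaceability. His examples include the monotone
case of our Lagrangian for $n=2$. Borel constructions appear in Floer
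theory in \cite{KLZ}, among other places, and the combination of Clifford
algebras with the Cardy relation is used in \cite{She}. Idel and Wolf
\cite{IW} deduced a normal form for unitary matrices from the
non-displaceability of the Clifford torus.
\end{remark}

The condition in Theorem \ref{th:main} is sufficient, and we do not claim
that it describes all Hermitian flows. We do not know whether $J_P$ can be
replaced by an arbitrary abelian subgroup of $GL_n(\Lambda)$. Our
Lagrangians are not monotone in general, and we rely on the foundations in
\cite{FOOO,AFOOO}.

Here is the plan of the paper. Section \ref{sc:flows} contains the
reduction to rank one, and Section \ref{sc:toda} translates the data into
Toda coordinates. The Lagrangian orbits are introduced in Section
\ref{sc:orbits}. Section \ref{sc:floer} lists the facts from Floer theory
that we use, and Section \ref{sc:borel} gives the Borel construction. The
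Floer cohomologies are computed in Section \ref{sc:potential}. The proof
of Theorem \ref{th:main} is completed in Section \ref{sc:intersection},
and the remaining statements are proved in Section \ref{sc:applications}.

\section{Flows} \label{sc:flows}

\begin{definition}
A \emph{network} consists of a finite set $I$, two permutations
$\sigma,\tau$ of $I$, elements $h_i\in\Lambda_0$ with $P(h_i)\ne0$, and
rational functions $g_i\in\Lambda(t)$ for $i\in I$. We require that each
$g_i$ be a product of integer powers of the polynomials $h_j-t$, and that
\begin{equation} \label{eq:network}
 g_i':=(h_i-t)\,g_i=(h_{\tau(i)}-t)\,g_{\sigma(i)}
 \quad\text{in }\Lambda(t).
\end{equation}
\end{definition}

We also regard $g_i$ and $g_i'$ as elements of $J_P$. Sections
\ref{sc:toda}--\ref{sc:intersection} are devoted to the following.

\begin{theorem} \label{th:network}
Let $n$ be even. For any network, there are Hermitian matrices $A_i$ and
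$Y_i$ such that $A_i$ has spectrum $\lambda(g_i)$ and
\[
 A_i+Y_i=A_{\sigma(i)}+Y_{\tau(i)} \qquad (i\in I).
\]
\end{theorem}

\begin{proposition} \label{pr:reduction}
Theorem \ref{th:network} implies Theorem \ref{th:main}.
\end{proposition}

\begin{proof}
Suppose first that $n$ is even. Fix $h_*\in\Lambda_0$ with $P(h_*)\ne0$,
and put $f_h=(h-t)/(h_*-t)$.

Every $g\in J_P$ is a scalar multiple of a product of $n$ elements $f_h$
with $h\in\Lambda_0$. To see this, represent $(h_*-t)^ng$ by a polynomial
$\gamma$ of degree less than $n$, and choose $c\in\Lambda^\times$ with
$\gamma/c\in\Lambda_0[t]$. The monic polynomial $P+\gamma/c$ has its roots
in $\Lambda_0$ and is congruent to $\gamma/c$ modulo $P$. None of these
roots is a root of $P$, since $g$ is invertible.

Write $g_\epsilon=\prod_C g_C^{C(\epsilon)}$, where $C$ runs over the
fundamental cycles of a spanning forest, viewed as flows with values
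$0,\pm1$. Factoring each $g_C$ gives
\[
 g_\epsilon=c_\epsilon\prod_{C}\prod_{k=1}^n f_{h(C,k)}^{\,C(\epsilon)},
\]
where $(c_\epsilon)$ is a flow in $\Lambda^\times$. For each edge
$\epsilon$, form two words $w_\epsilon$ and $w'_\epsilon$ in new and
pairwise distinct letters. Each of them has one letter $s$, with exponent
$C(\epsilon)$ and label $h_s=h(C,k)$, for every $(C,k)$ with
$C(\epsilon)\ne0$. Consider the words
\begin{equation} \label{eq:words}
 w'_\epsilon w_\epsilon^{-1}\quad\text{for each edge $\epsilon$},
 \qquad
 \prod_{\epsilon\text{ leaving }v}w_\epsilon
 \prod_{\epsilon\text{ entering }v}(w'_\epsilon)^{-1}
 \quad\text{for each vertex $v$}.
\end{equation}
Each letter occurs in them exactly twice, with opposite exponents. Under
$s\mapsto f_{h_s}$, every word in \eqref{eq:words} becomes
$1\in\Lambda(t)$.

Let $I$ be the set of occurrences of letters in \eqref{eq:words}. Let
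$\sigma$ send an occurrence to the cyclically next one in its word, and
let $\tau$ exchange the two occurrences of each letter. Put $h_i=h_s$ if
$i$ is the occurrence $s^{+1}$, and $h_i=h_*$ if it is $s^{-1}$. Let $g_i$
be the image in $\Lambda(t)$ of the part of the word preceding $i$. These
data form a network.

Take $A_i$ and $Y_i$ as in Theorem \ref{th:network}. The increments
$A_{\sigma(i)}-A_i=Y_i-Y_{\tau(i)}$ at the two occurrences of a letter are
opposite. Hence they define a homomorphism $\eta$ from the free group on
the letters to the additive group of Hermitian matrices, and $\eta$
vanishes on the words \eqref{eq:words}. It follows that
$\eta(w_\epsilon)=\eta(w'_\epsilon)$ and that these matrices form a flow.
At the beginning of each word we have $g_i=1$, so $A_i=0$. Therefore
$\eta(w'_\epsilon)$ has spectrum $\lambda(g_\epsilon/c_\epsilon)$; this
also holds when $w'_\epsilon$ is empty. The required flow is
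$\xi_\epsilon=\eta(w'_\epsilon)+(\val c_\epsilon)\cdot\mathrm{id}$.

Now let $n$ be odd. We may replace each vertex by a tree, since a flow
extends uniquely over the new edges. We may delete bridges, on which every
flow is trivial. Thus we can assume that the graph is connected and
bridgeless, with all degrees two or three. After reversing some edges, it
has a positive real flow $\varphi$, which we scale so that
$\varphi_\epsilon>\lambda_1(g_\epsilon)$ for all $\epsilon$.

Choose $a\in\Lambda_0$ such that $P(a)$ is a unit. Then
$\Lambda_0[t]/((t-a)P)\cong\Lambda_0[t]/(P)\times\Lambda_0$. The even
case, applied to $(g_\epsilon,T^{\varphi_\epsilon})$, gives a Hermitian
flow $\tilde\xi$ of size $n+1$, in which $\varphi_\epsilon$ is the largest
eigenvalue of $\tilde\xi_\epsilon$ and is simple. At a trivalent vertex we
have $\tilde\xi_1=\tilde\xi_2+\tilde\xi_3$ and
$\varphi_1=\varphi_2+\varphi_3$, so the top eigenvector of $\tilde\xi_1$
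is also that of $\tilde\xi_2$ and $\tilde\xi_3$. By connectedness, all
$\tilde\xi_\epsilon$ have the same top eigenvector. Restriction to its
orthogonal complement gives $\xi$.
\end{proof}

\section{Toda lattices} \label{sc:toda}

Put $R=\Lambda_0[t]/(P)$ and $R_\Lambda=R\otimes\Lambda$, and let
$\Res\colon R_\Lambda\to\Lambda$ be the coefficient of $t^{n-1}$. The
pairing $\Res(ff')$ on $R$ is unimodular. Hence, for $g\in J_P$, the
Hankel matrix of the form $\langle f,f'\rangle_g=\Res(gff')$ has the same
invariant factors as $g$. Let $\Delta_k(g)$ be its leading principal minor
of size $k$, with $\Delta_0=1$.

Suppose that no $\Delta_k(g)$ vanishes. Then there are monic orthogonal
polynomials $\pi_1,\dots,\pi_n$, which we number so that $\deg\pi_k=n-k$.
Their norms are
$N_k=\langle\pi_k,\pi_k\rangle_g=\Delta_{n-k+1}/\Delta_{n-k}$. In
$R_\Lambda$ they satisfy
\[
 t\pi_k=\pi_{k-1}+x_k\pi_k-q_k\pi_{k+1},
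 \qquad q_k=-N_k/N_{k+1},
\]
where $\pi_0=\pi_{n+1}=0$. Let $\sM(x,q)$ be the tridiagonal matrix with
diagonal entries $x_k$, superdiagonal entries $1$ and subdiagonal entries
$-q_k$. It represents multiplication by $t$, so that
\begin{equation} \label{eq:toda}
 \det\bigl(t-\sM(x,q)\bigr)=P(t).
\end{equation}
The next lemma is the classical Christoffel, or Darboux, transformation.

\begin{lemma} \label{lm:darboux}
Let $g'=(h-t)g$, and assume that the Hankel minors $\Delta_k$ of $g$ and
$g'$ are non-zero. Denote the quantities attached to $g'$ by primes, and
put $e_k=N_k'/N_k$ for $1\le k\le n$, $d_k=-N_k/N'_{k+1}$ for
$1\le k<n$, and $d_0=d_n=0$. Then $e_1\cdots e_n=P(h)$ and
\begin{equation} \label{eq:darboux}
 x_k=h-e_k+d_k,\quad x'_k=h-e_k+d_{k-1},\quad
 q_k=d_ke_{k+1},\quad q'_k=d_ke_k .
\end{equation}
\end{lemma}

\begin{proof}
The pairing
$\langle\pi_k,\pi'_j\rangle_{g'}=\langle\pi_k,(h-t)\pi'_j\rangle_g$ equals
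$N_k'$ for $j=k$, equals $-N_k$ for $j=k+1$, and vanishes otherwise. Hence
\[
 \pi_k=\pi'_k+d_k\pi'_{k+1},\qquad (h-t)\pi'_k=e_k\pi_k-\pi_{k-1}.
\]
Composing these formulas in the two possible orders gives
\eqref{eq:darboux}. Taking determinants gives the formula for $P(h)$.
\end{proof}

\begin{lemma} \label{lm:generic}
Let $g\in J_P$. If the reduction of $w\in R$ in $\bC^n$ lies outside a
certain proper algebraic subset, then $w$ is a unit and
$\val N_k(gw)=\lambda_k(g)$ for all $k$.
\end{lemma}

\begin{proof}
Define a linear form on the symmetric tensors in $R^{\otimes k}$ by
\[
 \ell(f)=\frac1{k!}\Res^{\otimes k}
 \Bigl(f\cdot\prod_j g(t_j)\prod_{j<j'}(t_j-t_{j'})^2\Bigr).
\]
By expansion of determinants, every $k\times k$ minor of the Hankel matrix
of $g$ is the value of $\ell$ on a product of two Schur polynomials.
Similarly $\Delta_k(gw)=\ell(w^{\otimes k})$. This is a polynomial in the
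coordinates of $w$, whose coefficients are the values of $\ell$ on the
monomial basis of the symmetric tensors. For generic reduction of $w$, its
valuation is the least valuation of a coefficient, and so is at most the
valuation of any of these minors. The opposite inequality holds because
$\Delta_k(gw)$ is a minor for $gw$, and $\lambda(gw)=\lambda(g)$ for a
unit $w$. Thus $\val\Delta_k(gw)=\lambda_{n-k+1}(g)+\dots+\lambda_n(g)$.
\end{proof}

For fixed $q$, let $\cB(q)$ be the quotient of $\Lambda[x_1,\dots,x_n]$ by
the relations \eqref{eq:toda}. The leading terms of these relations are
the elementary symmetric polynomials. Hence the algebras $\cB(q)$ form a
flat family of rank $n!$.

\begin{lemma} \label{lm:reduced}
If $P$ has distinct roots, then $\cB(q(g))$ is reduced for $g$ in a
non-empty Zariski open subset of $R_\Lambda$.
\end{lemma}

\begin{proof}
The algebra $\cB(0)$ is reduced, so it suffices to show that
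$g\mapsto q(g)$ is dominant. For given $q$ there are finitely many $x$.
The pair $(x,q)$ determines $\pi_1,\dots,\pi_{n-1}$, which span the kernel
of $f\mapsto\Res(gf)$, and so it determines $g$ up to a scalar. The fibers
of the map therefore have dimension at most one.
\end{proof}

We now fix a network, with $n$ even, and normalize it in three steps.

First, the function $\lambda$ is locally constant on $GL_n(\Lambda)$. We
may therefore perturb $P$ and the $h_i$, keeping the equalities among the
$h_i$, without affecting \eqref{eq:network} or the invariant factors. We
may also translate $t$ by an element of $\Lambda_0$. In this way we
arrange that the roots $a_1,\dots,a_n$ of $P$ are distinct and non-zero,
that they sum to zero, and that no $P(h_i)$ is a critical value of $P$.

Second, we multiply all $g_i$ and $g_i'$ by one unit $w\in R$, chosen so
that the conclusions of Lemmas \ref{lm:generic} and \ref{lm:reduced} hold
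for all of them. This is possible because the set allowed by Lemma
\ref{lm:generic} is Zariski dense in $R_\Lambda$. Call the elements of
$I\times\{+,-\}$ the \emph{vertices} of the network, and attach to them
the triples
\[
 (i,+)\colon\ (g_i,h_i,g'_i),\qquad
 (i,-)\colon\ (g_{\sigma(i)},h_{\tau(i)},g'_i).
\]
At a vertex with triple $(g,h,g')$, Lemma \ref{lm:darboux} gives $d_k$ and
$e_k$ with
\[
 \val e_k=\lambda_k(g')-\lambda_k(g),\qquad
 \val d_k=\lambda_k(g)-\lambda_{k+1}(g').
\]
These numbers are non-negative. Indeed, $R/(h-t)$ is cyclic over
$\Lambda_0$, so $\lambda(h-t)=(\val P(h),0,\dots,0)$. It remains to apply
Weyl's inequality $\lambda_{j+k-1}(ff')\le\lambda_j(f)+\lambda_k(f')$ for
invariant factors to $g'=(h-t)g$ and to $g=(h-t)^{-1}g'$.

Third, fix $\delta>0$. Multiply all the quantities $a,h,x,x',d,e$ by
$T^\delta$ and all $q,q'$ by $T^{2\delta}$, and replace $P$ by the monic
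polynomial with the new roots. \emph{From now on these letters denote the
rescaled quantities.} Using the original lists $\lambda(g_i)$ and
$\lambda(g'_i)$, put
\begin{equation} \label{eq:spectra}
 \lambda(i)_k=\lambda_k(g_i)-2k\delta,\qquad
 \nu(i)_k=\lambda_k(g'_i)-(2k-1)\delta,\qquad
 r(i)=\val P(h_i).
\end{equation}
All our equations are homogeneous, so the result has the following
properties.
\begin{itemize}
\item[(T1)] The $a_l$ are non-zero, have positive valuation, and sum to
zero. At each vertex, \eqref{eq:darboux} holds, and \eqref{eq:toda} holds
for both $(x,q)$ and $(x',q')$.
\item[(T2)] If $(\lambda,r,\nu)$ are the data \eqref{eq:spectra} belonging
to the triple of a vertex, then
\[
 \val e_k=\nu_k-\lambda_k>0,\qquad \val d_k=\lambda_k-\nu_{k+1}>0,\qquad
 r=\textstyle\sum_k(\nu_k-\lambda_k).
\]
\item[(T3)] At each vertex, the algebras $\cB(q)$, $\cB(q')$ and
$\Lambda[t]/(P(t)-P(h))$ are reduced.
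\end{itemize}

\section{Lagrangian orbits} \label{sc:orbits}

Let $\cO_\lambda$ be the set of Hermitian matrices with spectrum
$\lambda$. We identify it with a flag manifold by ordering the eigenspaces
according to decreasing eigenvalues. Its Kostant--Kirillov form is
normalized so that the Schubert curves have areas
$\lambda_k-\lambda_{k+1}$. Suppose that
\[
 \nu_1>\lambda_1>\nu_2>\dots>\nu_n>\lambda_n,\qquad
 r=\textstyle\sum_k(\nu_k-\lambda_k),
\]
and consider
\[
 X_0=\{(A,Y,-B)\mid A\in\cO_\lambda,\ Y\in\cO_{(r,0,\dots,0)},\
 B\in\cO_\nu\},\qquad L_0=\{B=A+Y\}.
\]
The product $X_0$ of the orbits of $A$, $Y$ and $-B$ parametrizes triples
$(F,\ell,F')$ of a complete flag, a line and a complete flag in $\bC^n$.
The subset $L_0$ is the zero set of the moment map of $G=SU(n)$. We have
irreducible $G$-invariant divisors
\begin{align*}
 D_k&=\{F_k+F'_{n-k}\ne\bC^n\} &&(1\le k<n),\\
 E_k&=\{F_{k-1}+\ell+F'_{n-k}\ne\bC^n\} &&(1\le k\le n).
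\end{align*}
Let $\sx_k$, $\sh$ and $\sx'_k$ be the first Chern classes of the duals of
$F_k/F_{k-1}$, $\ell$ and $F'_{n-k+1}/F'_{n-k}$. The divisors are zero
loci of determinants. With $D_0=D_n=0$, this gives
\begin{equation} \label{eq:classes}
 \sx_k=\sh-E_k+D_k,\qquad \sx'_k=\sh-E_k+D_{k-1},\qquad
 n\sh=\textstyle\sum E_k-\sum D_k
\end{equation}
in $G$-equivariant cohomology.

\begin{lemma} \label{lm:orbit}
The set $L_0$ is a Lagrangian submanifold and a free $PU(n)$-orbit. The
group $H_2(X_0,L_0)$ has a basis $\beta_{D_k},\beta_{E_k}$ dual to the
divisors. These classes have Maslov index two and areas
\[
 \omega(\beta_{D_k})=\lambda_k-\nu_{k+1},\qquad
 \omega(\beta_{E_k})=\nu_k-\lambda_k .
\]
The Schubert curves on which $F_k$, $F'_{n-k}$ and $\ell$ vary have the
respective classes
\begin{equation} \label{eq:curves}
 \beta_{D_k}+\beta_{E_{k+1}},\qquad \beta_{D_k}+\beta_{E_k},\qquad
 \beta_{E_1}+\dots+\beta_{E_n}.
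\end{equation}
\end{lemma}

\begin{proof}
If $A$ is diagonal and $Y=yy^*$, then
\[
 \frac{\det(t-A-Y)}{\det(t-A)}=1-\sum_k\frac{|y_k|^2}{t-\lambda_k}.
\]
Thus $\nu$ determines the numbers $|y_k|^2$, and strict interlacing says
that they are positive. So $L_0$ is a single free orbit of $PU(n)$. It is
isotropic, and its dimension $n^2-1$ equals $\dim_\bC X_0$.

Off the divisors, $F$ and $F'$ are opposite and all coordinates of $\ell$
in an adapted basis are non-zero. The complement of the divisors is
therefore a free $PGL_n(\bC)$-orbit. It contains $L_0$, since the
complexification of a Lagrangian orbit is open, and it deformation
retracts onto $L_0$. Duality now gives the basis of $H_2(X_0,L_0)$.

The intersection numbers \eqref{eq:curves} are read off from the
determinants. The Schubert curves form a basis of
$H_2(X_0;\bQ)=H_2(X_0,L_0;\bQ)$. They have areas
$\lambda_k-\lambda_{k+1}$, $\nu_k-\nu_{k+1}$, $r$ and Maslov indices
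$4$, $4$, $2n$, which determines the remaining assertions.
\end{proof}

For $n=2$ the three areas express the triangle inequalities, and they are
the valuations of the three terms of a summand in \eqref{eq:W}.

\section{Floer cohomology} \label{sc:floer}

Let $M$ be a simply connected compact K\"ahler manifold with only even
cohomology, and let $L\subset M$ be a connected, oriented, spin Lagrangian
submanifold of even dimension. Assume that non-constant holomorphic disks
have positive Maslov index $\mu$, and that non-constant holomorphic
spheres have Chern number at least two.

A \emph{weight} is a homomorphism
\[
 H_2(M,L)\longrightarrow\Lambda^\times,\qquad \beta\longmapsto z_\beta,
 \qquad\text{with }\val z_\beta=\omega(\beta).
\]
It combines a bulk class of degree two with a local system of rank one.
Its restriction to $H_2(M)$ defines the quantum cohomology ring
$QH(M)=(H^*(M;\Lambda),*)$. Let $n_\beta$ be the count of holomorphic
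disks through a point of $L$ in a class $\beta$ of Maslov index two. The
potential function is $W=\sum n_\beta z_\beta$.

We use the following facts, in the canonical model on $H^*(L;\Lambda)$.
They are established in \cite{FOOO,AFOOO}; see also \cite{Cho2,Fuk} for
(F3). In particular, the ring homomorphism in (F2) and the duality and
Cardy relation in (F4) are among the main results of \cite{AFOOO}. We only
need their parts of Hochschild length zero.

\begin{itemize}
\item[(F1)] There are a differential
$\fm_1=\sum_{\beta\ne0}\fm_{1,\beta}z_\beta$ and a unital product
$\sum_\beta\fm_{2,\beta}z_\beta$ satisfying the Leibniz rule. The
operation $\fm_{k,\beta}$ has degree $2-k-\mu(\beta)$. With the usual
adjustment of signs, $\fm_{2,0}$ is the cup product and the cohomology
$HF(L)$ is an associative algebra.

\item[(F2)] There is a unital map $\CO=\sum\CO_\beta z_\beta$ from $QH(M)$
to $\fm_1$-cycles, where $\CO_\beta$ has degree $-\mu(\beta)$ and $\CO_0$
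is restriction. Its image is central in $HF(L)$, and
\[
 \CO(c*c')-\CO(c)\CO(c')=\fm_1K(c,c')
\]
for an operation $K=\sum K_\beta z_\beta$ with $\deg K_\beta=-1-\mu(\beta)$.

\item[(F3)] For $\theta\in H^1(L)$ and $c\in H^2(M,L)$,
\[
 \fm_1\theta=\pm\sum\theta(\partial\beta)n_\beta z_\beta\cdot1,\qquad
 \CO(c)\equiv\sum c(\beta)n_\beta z_\beta\cdot1\mod\fm_1H^1(L;\bC).
\]
If $\fm_1$ vanishes on $H^1(L)$, then
$\theta\theta'+\theta'\theta
=\pm\sum\theta(\partial\beta)\theta'(\partial\beta)n_\beta z_\beta\cdot1$.

\item[(F4)] There is a map $\OC\colon HF(L)\to QH(M)$ such that
$\langle\OC(\alpha),c\rangle=\pm\int_L\CO(c)\,\alpha$ for even $\alpha$,
where $\langle\,,\rangle$ is the Poincar\'e pairing and the sign is
independent of $c$. Suppose that the weights on $L$ and $L'$ agree on
$H_2(M)$ and give the same value of $W$. Then for even $\alpha\in HF(L)$
and $\alpha'\in HF(L')$,
\[
 \langle\OC(\alpha),\OC(\alpha')\rangle
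 =\pm\Str\bigl(HF(L,L')\to HF(L,L'),\ b\mapsto\alpha b\alpha'\bigr).
\]
We use this when $L=L'$, and when $L\cap L'=\emptyset$, in which case the
right hand side is zero.
\end{itemize}

Only sums of classes of holomorphic disks and spheres contribute to these
operations. Each identity comes from moduli spaces of fixed homology
class, and holds separately in each class. This allows arbitrary weights,
and it allows us to treat the $z_\beta$ as formal variables in
(F1)--(F3).

\section{Borel constructions} \label{sc:borel}

Let $Z$ be the product over $i\in I$ of the manifolds $X_0$ with data
$(\lambda(i),r(i),\nu(i))$. Write its points as $(A_i,Y_i,-B_i)_{i\in I}$,
and put
\[
 L^+=\{B_i=A_i+Y_i\text{ for all }i\},\qquad
 L^-=\{B_i=A_{\sigma(i)}+Y_{\tau(i)}\text{ for all }i\}.
\]
By (T2), after regrouping the factors of $Z$, the set $L^\pm$ is the
product of the Lagrangian orbits attached to the vertices $(i,\pm)$. Our
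goal is to show that $L^+\cap L^-\ne\emptyset$.

Complex conjugation of matrices is an antisymplectic involution of $Z$
preserving $L^\pm$. Let $g\in G$ act on $X=Z\times Z$ by $(g,\bar g)$, and
set
\[
 L_1=\{(p,\bar p)\mid p\in Z\},\qquad L_2=L^+\times L^- .
\]
Then $L_1\cap L_2\cong L^+\cap L^-$. Both are connected $G$-invariant
Lagrangians, so they lie in the zero set of the moment map. The manifold
$L_2$ is parallelizable, and $L_1\cong Z$ is spin because $n$ is even.

Let $\bT\subset G$ be the diagonal torus, with the first $n-1$ diagonal
entries $t_1,\dots,t_{n-1}$ as coordinates. For a large even integer $N$,
let $t_l$ act on the $l$-th factor of $(\bC^{N+1})^{n-1}$ by $t_l^{-1}$,
and define
\[
 \hX=\bigl(X\times(\bC^{N+1}\setminus0)^{n-1}\bigr)/\bT_\bC
 \longrightarrow(\bP^N)^{n-1}.
\]
Let $S\subset(\bC^{N+1})^{n-1}$ be the product torus whose circles in the
$l$-th factor bound area $\val a_l$. The moment map of $X$ is bounded,
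while $(N+1)\val a_l\to\infty$. So for large $N$, the symplectic reduction
at the level containing $L_1\times S$ and $L_2\times S$ is $\hX$. This
gives a K\"ahler form on $\hX$. For $L=L_1,L_2$ we obtain a Lagrangian
\[
 \hL=(L\times S)/\bT\cong L\times(S^1)^{N(n-1)}
\]
of even dimension, fibered over a product of Clifford tori. The
Lagrangians $\hL_1$ and $\hL_2$ meet if and only if $L_1$ and $L_2$ do.

Since $G$ is simply connected, its action lifts to any spin structure on
$L$. This gives a spin structure on the vertical tangent bundle of $\hL$,
which we combine with the standard one on the Clifford tori. For
$1\le l<n$ and $0\le j\le N$, let $\beta_{lj}$ be the class of a disk
which is constant in $X$ and fills the $(l,j)$-th circle of $S$. It has
area $\val a_l$ and Maslov index two.

\begin{lemma} \label{lm:borel}
For large $N$ and $L=L_1,L_2$, the following hold.
\begin{enumerate}
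\item A holomorphic sphere in $\hX$ either lies in a fiber or has Chern
number greater than $n$.
\item One has $H_2(\hX,\hL)=H_2(X,L)\oplus\bigoplus\bZ\beta_{lj}$. The
class of a holomorphic disk is the sum of the class of a holomorphic disk
in $(X,L)$ and a non-negative combination of the $\beta_{lj}$. Moreover
$n_{\beta_{lj}}=1$.
\item There are classes $\gamma_l$, independent of $L$, such that
$H_2(\hX)=H_2(X)\oplus\bigoplus\bZ\gamma_l$ and $\gamma_l$ maps to
$\sum_j\beta_{lj}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The anticanonical bundle of $X$ is generated by finitely many weight
vectors for $\bT$. Hence the relative anticanonical bundle of $\hX$
becomes globally generated after twisting by $\cO(C,\dots,C)$, with $C$
independent of $N$. A curve of total degree $d>0$ in the base has Chern
number at least $(N+1-C)d$.

(2) The pair $(X\times(\bC^{N+1}\setminus0)^{n-1},L\times S)$ has no
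homology in degrees below two, and its second homology is
$H_2(X,L)\oplus H_1(S)$. Dividing by the torus does not change this group.
A holomorphic disk in the base with boundary on the Clifford tori lifts,
by Blaschke products, to a disk with boundary on $S$ \cite{Cho1}. This
lift trivializes the bundle, so a holomorphic disk in $(\hX,\hL)$ lifts to
a pair of disks with boundaries on $L$ and $S$. Areas and Maslov indices
add.

For the class $\beta_{lj}$, the component in $X$ is constant. The vertical
part of the linearized problem is then constant, and so is its spin
framing along the boundary. Thus the disks are regular, and their signed
count is the count $1$ for the Clifford torus \cite{Cho1}.

(3) Every line bundle on $X$ has a unique $G$-equivariant structure, and
hence induces a line bundle on $\hX$. Let $\gamma_l$ have degree zero on
all of these and project to a line in the $l$-th factor of the base.
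Intersecting with the coordinate hyperplanes shows that its image is
$\beta+\sum_j\beta_{lj}$ for some $\beta\in H_2(X,L)$.

The free abelian group $H_2(X,L)$ is detected by equivariant line bundles
with an invariant trivialization along $L$. For $L_2$ these come from the
divisors of Section \ref{sc:orbits}. For $L_1$ they are the bundles
$\mathcal L\boxtimes\mathcal L$, trivialized by an invariant metric on
$\mathcal L$. The corresponding relative classes vanish on $\gamma_l$ and
on each $\beta_{lj}$, so $\beta=0$.
\end{proof}

Disks in $(X,L_2)$ and spheres in the homogeneous space $X$ meet all the
divisors $D_k$ and $E_k$ non-negatively. A non-constant disk in $(X,L_1)$
doubles to a sphere in $Z$, and so has Maslov index at least four. Hence
$\hL_1$ and $\hL_2$ satisfy the assumptions of Section \ref{sc:floer}.

The classes $\sx_k,\sx'_k,\sh$ and the divisors $D_k,E_k$ of each factor
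extend to $\hX$ by equivariance, and \eqref{eq:classes} remains valid at
each vertex. Let $\su_1,\dots,\su_{n-1}$ be the hyperplane classes of the
base, and put $\su_n=-\su_1-\dots-\su_{n-1}$. By Lemma \ref{lm:borel}(1),
only curves in fibers contribute to a quantum product of at most $n$
classes of degree two. Such products are therefore computed by the
equivariant quantum cohomology of $X$. Its presentation \cite{GK,Kim}
gives the following relations in $QH(\hX)$ for the factors of $X$:
\begin{equation} \label{eq:QH}
 \det\bigl(t-\sM(\sx,q)\bigr)=\det\bigl(t-\sM(\sx',q')\bigr)
 =\prod_{l=1}^n(t\mp\su_l),\qquad
 \prod_{l=1}^n(\sh\mp\su_l)=q_0 .
\end{equation}
Here $q_k$, $q'_k$ and $q_0$ stand for the weights of the curves
\eqref{eq:curves}. The upper sign applies to the first copy of $Z$ and the
lower sign to the second. The ring $H^*(\hX)$ is generated in degree two,
and quantum corrections lower the degree, so the same is true of
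$QH(\hX)$.

\section{Potential functions} \label{sc:potential}

Write $z_{lj}$ for the weight of $\beta_{lj}$. For a divisor $D$ equal to
$D_k$ or $E_k$ at some vertex, write $z_D$ and $n_D$ for the weight and
the disk count of $\beta_D$. The potential function of $\hL_2$ is
\[
 W=\sum_D n_Dz_D+\sum_{l,j}z_{lj}.
\]
We do not compute the $n_D$ directly. What we need about them follows from
\eqref{eq:QH}.

\begin{proposition} \label{pr:L2}
At every vertex, $n_{D_k}n_{E_k}=n_{D_k}n_{E_{k+1}}=1$ for $1\le k<n$.
Define a weight on $\hL_2$ by $z_{lj}=a_l$ and by
\begin{equation} \label{eq:weight}
 n_{D_k}z_{D_k}=\pm d_k,\qquad n_{E_k}z_{E_k}=\pm e_k
 \qquad\text{at the vertex }(i,\pm).
\end{equation}
For this weight $\fm_1=0$, and $\CO=\chi\cdot1$ for a ring homomorphism
$\chi\colon QH(\hX)\to\Lambda$. It satisfies $\chi(\su_l)=a_l$ and
\begin{equation} \label{eq:chi}
 \chi(\sx_k)=\pm x_k,\qquad \chi(\sx'_k)=\pm x'_k,\qquad \chi(\sh)=\pm h
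 \qquad\text{at the vertex }(i,\pm).
\end{equation}
\end{proposition}

\begin{proof}
We first treat the weights as variables. Let $\cR=\bC[z_D,z_{lj}]$, with
all variables in degree two, and let $C=H^*(\hL_2;\bC)\otimes\cR$. By
Lemma \ref{lm:borel}, a sum of classes of holomorphic disks and spheres
with total Maslov index at most $2n$ is a non-negative combination of the
$\beta_D$ and $\beta_{lj}$. So all operations used below, in total degree
at most $2n$, are defined over $\cR$. The \emph{leading term} of an
element of $C$ is its value at $z=0$. Note that $H^*(\hL_2;\bC)$ is an
exterior algebra, generated by $H^1$ and by one class of degree $2k-1$ for
each vertex and each $k=2,\dots,n$.

\medskip\noindent\emph{Step 1: exact scalars.}
By (F3), the elements of $\fm_1H^1$ span the differences $z_{lj}-z_{l0}$.
Modulo these, $\CO(D)=n_Dz_D\cdot1$ and $\CO(\su_l)=z_{l0}\cdot1$ for
$l<n$. For a vertex $v$ and $2\le k\le n$, take the coefficient of
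$t^{n-k}$ in the relation \eqref{eq:QH} for $\sx$. Express $\sx$ by
\eqref{eq:classes}, and substitute $n_Dz_D$ for $D$ and $z_{l0}$ for
$\su_l$, $l<n$. This gives a polynomial
\[
 Q_{v,k}=F_{v,k}-(\pm1)^kU_k\in\cR
\]
of degree $2k$. Here $F_{v,k}$ involves only the variables $z_D$ at $v$,
and $U_k\ne0$ involves only the $z_{l0}$. By (F2), there is
$\eta_{v,k}\in C$ of degree $2k-1$ with
\[
 \fm_1\eta_{v,k}=Q_{v,k}\cdot1 .
\]
Let $\cI_k\subset\cR$ be the ideal generated by the $z_{lj}-z_{l0}$ and by
all $Q_{v,k'}$ with $k'<k$. Consider the following statement.
\begin{itemize}
\item[$(*_k)$] As $v$ varies, the $Q_{v,k}$ are linearly independent over
$\bC$ modulo $\cI_k$.
\end{itemize}
To prove it, it suffices to find for each $v$ a point, over some extension
of $\bC$, at which $F_{v,k}\ne0$ and $F_{v,k'}=0$ for $k'<k$. Indeed, one
can then set all the other variables equal to zero.

\medskip\noindent\emph{Step 2: generators.}
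We claim that if $(*_2),\dots,(*_k)$ hold, then $H^1$ and the leading
terms of the $\eta_{v,k'}$ with $k'\le k$ generate all classes of degree
at most $2k-1$.

Argue by induction on $k$. Suppose that $\eta=\sum_vc_v\eta_{v,k}$, with
$c_v\in\bC$, has a decomposable leading term. All its other terms have
cohomological degree less than $2k-1$. The Floer product differs from the
cup product by terms of lower cohomological degree. By descending
induction on this degree, $\eta$ is an $\cR$-linear combination of
iterated Floer products of elements of $H^1$ and of the $\eta_{v,k'}$ with
$k'<k$. The Leibniz rule gives $\fm_1\eta\in\cI_kC$, that is,
$\sum c_vQ_{v,k}\in\cI_k$. So all $c_v$ vanish by $(*_k)$. The space of
indecomposables in degree $2k-1$ has dimension equal to the number of
vertices, and the claim follows.

\medskip\noindent\emph{Step 3: the disk counts.}
In this step and the next, $d_k$ and $e_k$ denote the polynomials
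$n_{D_k}z_{D_k}$ and $n_{E_k}z_{E_k}$ at $v$, and $x_k,x'_k$ denote the
linear forms in them given by \eqref{eq:classes}. We have
\[
 -2F_{v,2}=\tr\sM(x,q)^2=\sum x_k^2-2\sum z_{D_k}z_{E_{k+1}} .
\]
This polynomial is non-zero. If some $n_D$ at $v$ is non-zero, then
$z_D^2$ has a positive coefficient, and otherwise only the second sum
remains. Thus $(*_2)$ holds.

By Step 2, every element of $C$ of degree three is an $\cR$-linear
combination of products of elements of $H^1$ and the $\eta_{v,2}$. Its
differential therefore lies in $\cI_3C$. The relation \eqref{eq:QH} for
$\sx'$ gives another exact scalar $F'_{v,2}-U_2$ of degree four, which
consequently belongs to $\cI_3$. After setting $z_{lj}=z_{l0}$, it is a
linear combination of the $Q_{v',2}$ with constant coefficients.
Comparing the variables which occur gives $F'_{v,2}=F_{v,2}$. Since
$\sum x_k^2-\sum x_k'^2=2\sum d_k(e_{k+1}-e_k)$, this equality reads
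\[
 \sum_k d_k(e_{k+1}-e_k)=\sum_k z_{D_k}(z_{E_{k+1}}-z_{E_k}).
\]
Comparing coefficients proves the first assertion of the proposition.

\medskip\noindent\emph{Step 4: higher degrees.}
By Step 3, the $d_k$ and $e_k$ are coordinates on the space of weights at
$v$, and the curves \eqref{eq:curves} in the two flag factors have weights
$d_ke_{k+1}$ and $d_ke_k$. Apply Lemmas \ref{lm:darboux} and
\ref{lm:generic} to the polynomial $t^n+t^{n-k}$, with generic $g$ and
$h$. Its roots sum to zero, so \eqref{eq:darboux} agrees with
\eqref{eq:classes}. We obtain a point $(d,e)$ at which
$\det(t-\sM(x,q))=t^n+t^{n-k}$. This proves $(*_k)$ for all $k$. Hence
$H^1$ and the leading terms of the $\eta_{v,k}$ generate $H^*(\hL_2)$.

\medskip\noindent\emph{Step 5: specialization.}
Formula \eqref{eq:weight} defines a weight, by (T2) and Lemma
\ref{lm:orbit}. By (T1), all $Q_{v,k}$ vanish at this weight. For the
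vertices $(i,-)$ we use that $\sM(-x,q)$ has eigenvalues $-a_l$. Thus the
elements of $H^1$ and the $\eta_{v,k}$ become cycles. Their iterated
products span $H^*(\hL_2;\Lambda)$, so $\fm_1=0$. By (F3), the classes of
degree two act by the scalars stated. They generate $QH(\hX)$, which
finishes the proof.
\end{proof}

From now on $QH(\hX)$ is defined by the weight \eqref{eq:weight}. Each
factor of $Z$ belongs to one vertex $(i,+)$ and one vertex $(i',-)$, and
these two vertices carry the same element $g$, $h$ or $g'$ on that factor.
Hence the Schubert curves of a flag factor have the same weights, $q_k$ or
$q'_k$, in both copies of $Z$. Applying $\chi$ to the last relation in
\eqref{eq:QH} shows that the line in a projective factor has weight
$(\pm1)^nP(h)=P(h)$ in both copies.

The image of $H_2(L_1)$ in $H_2(X)$ consists of the classes
$(\gamma,-\gamma)$, and $L_1$ is simply connected. So the weight on
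$H_2(X)$ descends to $H_2(X,L_1)$. Setting $z_{lj}=a_l$ defines a weight
on $\hL_1$. By Lemma \ref{lm:borel}(3), the weights on $\hL_1$ and $\hL_2$
agree on $H_2(\hX)$.

\begin{proposition} \label{pr:L1}
There is a central even idempotent $\mathbf e\in HF(\hL_1)$ such that
$\CO(c)\,\mathbf e=\chi(c)\,\mathbf e$ for all $c\in QH(\hX)$, and
$\mathbf e\,HF(\hL_1)$ is a non-degenerate Clifford algebra on $N(n-1)$
odd generators.
\end{proposition}

\begin{proof}
The potential function of $\hL_1$ is $\sum z_{lj}$. Evaluation on the
$\partial\beta_{lj}$ identifies $H^1(\hL_1)$ with the space of vectors
$(\theta_{lj})$ such that $\sum_j\theta_{lj}=0$ for each $l$. By (F3),
these classes are cycles. They satisfy the relations of the Clifford
algebra $\Cl$ of the non-degenerate form
$\pm\sum_{l,j}a_l\theta_{lj}\theta'_{lj}$.

Let $c$ be one of the classes $\sx_k,\sx'_k,\sh$ on $Z$, and let $c^+$ and
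$c^-$ be its two copies on $\hX$. The ring $H^*(\hL_1)$ is generated by
$H^1$ and the restrictions of the $c^+$. Hence the Floer products of the
cycles $\theta$ and $\CO(c^+)$ span the whole complex, and $\fm_1=0$.

By (F3) we have $\CO(\su_l)=a_l$. As in the proof of Lemma
\ref{lm:borel}(3), the class $c^++c^-$ has a relative lift which vanishes
on all $\beta_{lj}$. So $\CO(c^-)=-\CO(c^+)$.

Let $\cB$ be the tensor product, over the factors of $Z$, of the algebras
in (T3). It is reduced and has dimension $\dim H^*(Z)$. The relations
\eqref{eq:QH} give a surjective algebra homomorphism
$\cB\otimes\Cl\to HF(\hL_1)$, which is an isomorphism by comparison of
dimensions. The values $\chi(c^+)$ define a point of
$\operatorname{Spec}\cB$, and we let $\mathbf e$ be its idempotent. By
\eqref{eq:chi} we have $\chi(c^-)=-\chi(c^+)$. So
$\CO(c)\,\mathbf e=\chi(c)\,\mathbf e$ holds for all classes of degree
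two, and therefore for all classes.
\end{proof}

\section{Lagrangian intersections} \label{sc:intersection}

\begin{proposition} \label{pr:meet}
The Lagrangians $L^+$ and $L^-$ intersect.
\end{proposition}

\begin{proof}
Half the Maslov class is a relative lift of $c_1(\hX)$. By (F3), the
potential functions of $\hL_1$ and $\hL_2$ therefore both take the value
$\chi(c_1)$. Define $v_\chi\in QH(\hX)$ by
$\langle v_\chi,c\rangle=\chi(c)$.

Let $\theta_1,\dots,\theta_\rho$ be an orthogonal basis of $H^1(\hL_1)$,
where $\rho=N(n-1)$ is even, and put
$\alpha=\mathbf e\,\theta_1\cdots\theta_\rho$. Then
$\alpha^2=\zeta\mathbf e$ for some $\zeta\ne0$, and
$\alpha b\alpha=(-1)^{|b|}\zeta\mathbf e\,b$ for $b$ of parity $|b|$. The
supertrace of this operator is $2^\rho\zeta$. On the other hand, (F4) and
Proposition \ref{pr:L1} give $\OC(\alpha)=\pm\bigl(\int\alpha\bigr)v_\chi$.
The Cardy relation for $(\hL_1,\hL_1)$ thus yields
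\begin{equation} \label{eq:nonzero}
 \Bigl(\int\alpha\Bigr)^2\langle v_\chi,v_\chi\rangle=\pm2^\rho\zeta\ne0 .
\end{equation}

By Proposition \ref{pr:L2}, the class $\alpha'$ of a point in $\hL_2$ is a
Floer cycle, and $\OC(\alpha')=\pm v_\chi$. If $\hL_1$ and $\hL_2$ were
disjoint, the Cardy relation for this pair would give
$\bigl(\int\alpha\bigr)\langle v_\chi,v_\chi\rangle=0$, contradicting
\eqref{eq:nonzero}. Hence $\hL_1$ meets $\hL_2$, and $L^+$ meets $L^-$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:network} and \ref{th:main}]
For each $\delta>0$, Proposition \ref{pr:meet} gives Hermitian matrices
with $A_i+Y_i=A_{\sigma(i)}+Y_{\tau(i)}$. Their spectra are given by
\eqref{eq:spectra}, so they remain bounded as $\delta\to0$, and the
spectrum of $A_i$ tends to $\lambda(g_i)$. The limit of a convergent
subsequence proves Theorem \ref{th:network}. Theorem \ref{th:main} follows
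by Proposition \ref{pr:reduction}.
\end{proof}

\section{Planar graphs and Grassmannians of planes} \label{sc:applications}

\begin{proof}[Proof of Corollary \ref{cr:planar}]
We may assume that the graph is connected and embedded in the sphere. The
ratios $g_v/g_{v'}$ form a flow on the dual graph. Theorem \ref{th:main}
gives Hermitian matrices on the edges whose sum around every face is zero,
and so they are the differences $\xi_v-\xi_{v'}$ of a function on the
vertices. For the last assertion, take the complete graph on four vertices
with the elements $1$, $g_1$, $g_1g_2$ and $g_1g_2g_3$.
\end{proof}

Now let $n=2$. We identify traceless Hermitian matrices with vectors
$\xi\in\bR^3$ so that the eigenvalues are $\pm|\xi|$. Take
$P=t^2-\kappa^2$ with $\kappa\in\Lambda_0\setminus\{0\}$. For
$s\in\Lambda^\times$, the element
\[
 g(s)=\frac{s+s^{-1}}2+\frac{p(s)}2\,t,\qquad p(s)=\frac{s-s^{-1}}\kappa,
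\]
takes the values $s^{\pm1}$ at $t=\pm\kappa$. So $s\mapsto g(s)$ is a
homomorphism into the elements of $J_P$ of determinant one. If
$\val p(s)<0$, the identity $(s+s^{-1})^2=4+\kappa^2p(s)^2$ shows that
$p(s)/2$ is a matrix entry of $g(s)$ of least valuation. In this case
\begin{equation} \label{eq:ranktwo}
 \lambda(g(s))=\bigl(-\val p(s),\ \val p(s)\bigr).
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:main2}]
(1) The summand of \eqref{eq:W} for a triangle $i<j<k$ is
\[
 \frac{p_{ij}^2+p_{jk}^2+p_{ik}^2}{p_{ij}p_{jk}p_{ik}} .
\]
Put $c_{ij}=(s_j^2+s_i^2)/(s_j^2-s_i^2)$. At the point \eqref{eq:p}, the
derivatives of this summand with respect to $\log y(i,j)$, $\log y(j,k)$
and $\log y(i,k)$ are $\kappa c_{ij}$, $\kappa c_{jk}$ and
$-\kappa c_{ik}$. This follows from the identities
\begin{align*}
 \sinh^2b+\sinh^2(a+b)-\sinh^2a&=2\cosh a\,\sinh b\,\sinh(a+b),\\
 \sinh^2a+\sinh^2b-\sinh^2(a+b)&=-2\sinh a\,\sinh b\,\cosh(a+b),
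\end{align*}
read as identities of Laurent polynomials in $e^a=s_j/s_i$ and
$e^b=s_k/s_j$. A diagonal $(i,k)$ lies in two triangles, and the third
vertex is between $i$ and $k$ for exactly one of them. The two
contributions to the derivative therefore cancel.

(2) Draw $\Gamma$ inside the polygon and $\Gamma'$ outside it. Apply
Corollary \ref{cr:planar} to this planar graph and the elements $g(s_i)$.
By \eqref{eq:ranktwo}, we obtain an $m$-gon in $\bR^3$ in which the sides
and the diagonals of both triangulations have the lengths $u(i,j)$.
Lifting its sides through the Hopf map gives a point of $\Gr(2,m)$
\cite[Section 3]{NU}, and this point lies in
$L_\Gamma(u)\cap L_{\Gamma'}(u)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cr:R3}]
(1) A graph without bridges has a nowhere-zero real flow $\psi$. Take
$\kappa=T^c$ and $s_\epsilon=\exp(\psi_\epsilon)T^{\varphi_\epsilon}$.
Then $g(s_\epsilon)$ is a flow in $J_P$, and
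$\val p(s_\epsilon)=-|\varphi_\epsilon|-c$. Theorem \ref{th:main} and
\eqref{eq:ranktwo} give the assertion.

(2) For each edge with $r_\epsilon>0$, let $C_\epsilon$ be a cycle as in
the hypothesis, regarded as a flow with values $0,\pm1$. Put
$f=\sum c_\epsilon T^{-r_\epsilon}C_\epsilon$ with generic
$c_\epsilon\in\bC$. Then $\val f_\epsilon=-r_\epsilon$ if $r_\epsilon>0$,
and $f_\epsilon=0$ otherwise. For $P=t^2$, the elements $1+f_\epsilon t$
form a flow in $J_P$ with
$\lambda(1+f_\epsilon t)=(r_\epsilon,-r_\epsilon)$, and Theorem
\ref{th:main} applies.
\end{proof}

\begin{thebibliography}{AFOOO}

\bibitem[AFOOO]{AFOOO}
M.~Abouzaid, K.~Fukaya, Y.-G.~Oh, H.~Ohta and K.~Ono,
\emph{Quantum cohomology and split generation in Lagrangian Floer theory},
arXiv:2606.12257.

\bibitem[ACF]{ACF}
A.~Alekseev, M.~Christandl and T.~C.~Fraser,
\emph{The tetrahedral Horn problem and asymptotics of $U(n)$ $6j$ symbols},
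arXiv:2510.04877.

\bibitem[Cho1]{Cho1}
C.-H.~Cho,
\emph{Holomorphic discs, spin structures, and Floer cohomology of the
Clifford torus}, Int. Math. Res. Not. (2004), no.~35, 1803--1843.

\bibitem[Cho2]{Cho2}
C.-H.~Cho,
\emph{Products of Floer cohomology of torus fibers in toric Fano
manifolds}, Comm. Math. Phys. \textbf{260} (2005), 613--640.

\bibitem[CSW]{CSW}
M.~Christandl, M.~B.~\c{S}ahino\u{g}lu and M.~Walter,
\emph{Recoupling coefficients and quantum entropies}, arXiv:1210.0463.

\bibitem[EL]{EL}
J.~D.~Evans and Y.~Lekili,
\emph{Floer cohomology of the Chiang Lagrangian},
Selecta Math. \textbf{21} (2015), 1361--1404.

\bibitem[Fuk]{Fuk}
K.~Fukaya,
\emph{Cyclic symmetry and adic convergence in Lagrangian Floer theory},
Kyoto J. Math. \textbf{50} (2010), 521--590.

\bibitem[FOOO]{FOOO}
K.~Fukaya, Y.-G.~Oh, H.~Ohta and K.~Ono,
\emph{Lagrangian intersection Floer theory: anomaly and obstruction},
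AMS/IP Stud. Adv. Math. \textbf{46}, 2009.

\bibitem[Ful]{Ful}
W.~Fulton,
\emph{Eigenvalues, invariant factors, highest weights, and Schubert
calculus}, Bull. Amer. Math. Soc. \textbf{37} (2000), 209--249.

\bibitem[GK]{GK}
A.~Givental and B.~Kim,
\emph{Quantum cohomology of flag manifolds and Toda lattices},
Comm. Math. Phys. \textbf{168} (1995), 609--641.

\bibitem[HK]{HK}
J.-C.~Hausmann and A.~Knutson,
\emph{Polygon spaces and Grassmannians},
Enseign. Math. \textbf{43} (1997), 173--198.

\bibitem[HMM]{HMM}
H.~Houdrouge, B.~Miraftab and P.~Morin,
\emph{2-dimensional unit vector flows}, arXiv:2602.21526.

\bibitem[IW]{IW}
M.~Idel and M.~M.~Wolf,
\emph{Sinkhorn normal form for unitary matrices},
Linear Algebra Appl. \textbf{471} (2015), 76--84.

\bibitem[Jai]{Jain}
K.~Jain, \emph{Unit vector flows}, Open Problem Garden.

\bibitem[Kim]{Kim}
B.~Kim,
\emph{Quantum cohomology of flag manifolds $G/B$ and quantum Toda
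lattices}, Ann. of Math. \textbf{149} (1999), 129--148.

\bibitem[KLZ]{KLZ}
Y.~Kim, S.-C.~Lau and X.~Zheng,
\emph{$T$-equivariant disc potential and SYZ mirror construction},
arXiv:1906.11749.

\bibitem[Kos]{Kos}
B.~Kostant,
\emph{The solution to a generalized Toda lattice and representation
theory}, Adv. Math. \textbf{34} (1979), 195--338.

\bibitem[NU]{NU}
Y.~Nohara and K.~Ueda,
\emph{Potential functions on Grassmannians of planes and cluster
transformations}, arXiv:1711.04456.

\bibitem[Rie]{Rie}
K.~Rietsch,
\emph{A mirror symmetric construction of $qH_T^*(G/P)_{(q)}$},
Adv. Math. \textbf{217} (2008), 2401--2442.

\bibitem[She]{She}
N.~Sheridan,
\emph{On the Fukaya category of a Fano hypersurface in projective space},
Publ. Math. IH\'ES \textbf{124} (2016), 165--317.

\bibitem[Smi]{Smi}
J.~Smith,
\emph{Discrete and continuous symmetries in monotone Floer theory},
arXiv:1703.05343.

\bibitem[Tel]{Tel}
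C.~Teleman, \emph{Gauge theory and mirror symmetry}, arXiv:1404.6305.

\end{thebibliography}

\end{document}
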